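\documentclass[12pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\RR}{\mathfrak{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\wh}{\widehat}

\numberwithin{equation}{section}

\begin{document}

\title{On the exponent in Rado's single equation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $a$ and $b$ are non-zero integers with $|b/a| \notin \{1,2\}$,
then the least $N$ for which every $r$-colouring of $\{1,\dots,N\}$ has a
monochromatic solution to $ax-ay=bz$ lies between $\exp(\Omega_{a,b}(r^2))$ and
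$\exp(O_{a,b}(r^2\log^6 2r))$. The upper bound holds for every partition regular
equation and sharpens a theorem of Sanders. The lower bound shows that the
exponent $2$ in that theorem is best possible.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

An $r$-colouring of a set is a partition of it into at most $r$ classes. Given an
integer matrix $M$ with $d$ columns, write $\RR_M(r)$ for the least $N$ such that
every $r$-colouring of $[N]:=\{1,\dots,N\}$ has a class containing
$x_1,\dots,x_d$ with $Mx=0$. When such an $N$ exists for all $r$ we call $M$
partition regular.

Rado \cite{Rad33} proved that a non-zero row vector $\ba=(a_1,\dots,a_d)$ is
partition regular exactly when some non-empty set of its non-zero entries sums
to $0$. If all the entries sum to $0$ then $\ba$ is called invariant, and
$\RR_\ba(r)=1$. For any other partition regular $\ba$ we measure the growth of
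$\RR_\ba$ by the exponent
\begin{equation*}
C_\ba:=\limsup_{r \rightarrow \infty}\frac{\log\log \RR_\ba(r)}{\log r}.
\end{equation*}
An argument of Fox \cite[Theorem 5]{FK06} gives $C_\ba \geq 1$, and by Schur's
work \cite{Sch16} there is equality for $x+y=z$. Cwalina and Schoen \cite{CS17}
showed that $C_\ba \leq 4$ always. Sanders \cite[Theorem 1.1]{San26} reduced this
to $C_\ba \leq 2$ by proving $\RR_\ba(r) \leq \exp(O_\ba(r^2\log^{O(1)}2r))$;
his argument produces the twelfth power of the logarithm. Our first result
halves that power.

\begin{theorem}\label{thm.upper}
Suppose that $\ba \in \Z^d$ is non-zero and partition regular, and put
$h:=\sum_i|a_i|$. Then
\begin{equation*}
\RR_\ba(r) \leq \exp(O(r^2(\log 2r)^5\log 2rh)).
\end{equation*}
In particular $\RR_\ba(r) \leq \exp(O_\ba(r^2\log^6 2r))$.
\end{theorem}

The more important question is whether $r^2$ can be replaced by $r$. Sanders
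remarks that the second factor of $r$ appears to be a by-product of working with
Bohr sets, and it is absent from his finite field model. To our knowledge, too,
all earlier lower bounds for single equations are exponential in $r$. The main
purpose of this note is to show that the second factor is really there.

\begin{theorem}\label{thm.lower}
Suppose that $\ba \in \Z^d$ is partition regular, that its entries have highest
common factor $1$, and that at least one of the following holds:
\begin{enumerate}
\item[(i)] $|a_j|>\sum_{i \neq j}|a_i|$ for some $j$;
\item[(ii)] there is a prime $p$ such that $p \nmid \sum_{i \in I}a_i$ for every
non-empty $I \subset \{i: p \nmid a_i\}$.
\end{enumerate}
Then $\RR_\ba(r) \geq \exp(\Omega_\ba(r^2))$, and so $C_\ba=2$.
\end{theorem}

For example, (i) holds for $x-y=3z$ and (ii) holds for $2x-2y=z$. Any
non-invariant partition regular equation with three non-zero coefficients can be
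written as $ax-ay=bz$, and the two theorems give the exponent for nearly all of
these.

\begin{corollary}\label{cor.three}
Suppose that $a$ and $b$ are non-zero integers with $|b/a| \notin\{1,2\}$. Then
\begin{equation*}
\exp(\Omega_{a,b}(r^2)) \leq \RR_{(a,-a,-b)}(r) \leq \exp(O_{a,b}(r^2\log^6 2r)).
\end{equation*}
\end{corollary}

Indeed, we may take $a$ and $b$ coprime. If $|a|>1$ then (ii) holds for any prime
dividing $a$. If $|a|=1$ then $|b| \geq 3$ and (i) holds.

In \S\ref{sec.toy} we explain the lower bound in a polynomial ring, and in
\S\ref{sec.lower} we carry it over to the integers. The ingredients are
classical: digit expansions without carries, as used by Behrend \cite{Beh46}, and
the colourings by size and by last non-zero digit that go back to Rado. In one
dimension such colourings give exponential bounds (see \emph{e.g.}\
\cite[Lemma 4.1]{CDW22}). What is new is that they cost no more in $n$
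dimensions than in one, while $O(n)$ colours are enough to create $n$ dimensions.

In \S\ref{sec.upper} we prove Theorem \ref{thm.upper}. The scheme, including the
use of hereditary densities, is that of \cite{San26}, which builds on work of
Chapman and Prendiville \cite{CP20}, Kelley and Meka \cite{KM23}, and Bloom and
Sisask \cite{BS23}. Four of the six logarithms we save are due to Raghavan's
iterated sifting \cite{Rag26}. One more comes from narrowing the Bohr set by only
a polynomial factor at each step. The last comes from treating all popular
colours at once, so that $O(r)$ steps suffice.

\subsection{What is left?} We have not been able to close the gap of $\log^6 2r$
in Corollary \ref{cor.three}. Five of these logarithms come from the rank of the
Bohr sets; we have not investigated whether the recent work \cite{Fei26,HKL26}
on the Bogolyubov--Ruzsa lemma can reduce it.

Of the excluded cases, $|b/a|=1$ is Schur's equation, which has exponent $1$.
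This leaves $x-y=2z$ as the only three-variable equation whose exponent we do
not know. Colouring by a norm cannot work for it, because $(u,-u,u)$ is a
solution.

Some hypothesis like (i) or (ii) is also needed for longer equations. Many of
them can be solved using Ramsey's theorem for graphs and then have $C_\ba=1$; see
\cite{AH72}, \cite{Kos25} and \cite[\S1]{San26}, and \cite{MMPZ26,HLPP26} for
finer bounds on Schur-like equations. We do not have a classification in four or
more variables.

\section{A toy}\label{sec.toy}

The model in \cite[\S2]{San26} is a vector space with coefficients taken from the
field of scalars, so dilation by a coefficient preserves every subspace. To see
the effect of a dilation which does not, we replace $\Z$ by $\F_2[t]$. This
section is for illustration only.

\begin{proposition}
Suppose that $m,n \in \N$. Then the $2^{mn}-1$ non-zero polynomials in $\F_2[t]$
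of degree less than $mn$ have a $(2n+m)$-colouring with no monochromatic solution
to $tx-ty=z$.
\end{proposition}

\begin{proof}
Write $x_k$ for the coefficient of $t^k$ in $x$, with $x_{-1}:=0$. The equation
says that $z_k=x_{k-1}-y_{k-1}$ for all $k\geq 0$. For $0 \leq l<m$ call
$(x_{im+l})_{0 \leq i<n}$ the $l$th column of $x$.

If column $0$ of $x$ is non-zero, take the least $i$ with $x_{im}=1$ and give $x$
the colour $(i,x_{im-1})$. A solution in such a colour would have
$1=z_{im}=x_{im-1}-y_{im-1}=0$.

Otherwise, colour $x$ by the least $l \geq 1$ for which its $l$th column is
non-zero. In a solution of colour $l$, column $l-1$ of both $x$ and $y$ would
vanish, and hence so would column $l$ of $z$.
\end{proof}

The first $2n$ colours clear one coefficient in each of $n$ blocks. After that,
every further colour clears a coefficient in all the blocks simultaneously.

\section{Proof of Theorem \ref{thm.lower}}\label{sec.lower}

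The next result corresponds to the first stage of the toy. We state it for
systems since this needs no extra work. By a solution in $\Z^n$ we mean vectors
$u^{(1)},\dots,u^{(d)} \in \Z^n$ with $\sum_j a_ju^{(j)}=0$ for every row
$(a_1,\dots,a_d)$ of $M$.

\begin{proposition}\label{prop.box}
Suppose that $n,q,t,h \in \N$ with $q,h \geq 2$, and that $M$ is an integer
matrix whose rows have $\ell_1$-norm at most $h$ and do not all sum to $0$.
Suppose also that $\{-q,\dots,q\}^n\setminus\{0\}$ has a $t$-colouring with no
monochromatic solution. Then $\RR_M(h^2n+t)>q^n/2h$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.lower} assuming Proposition \ref{prop.box}]
Either hypothesis implies $\sum_ia_i \neq 0$; in case (ii), take
$I=\{i:p \nmid a_i\}$. We claim that there is $K=K(\ba)$ such that, for all $n$
and all $q \geq 2$, the set $\{-q,\dots,q\}^n\setminus\{0\}$ can be coloured with
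at most $K\log q$ colours and no monochromatic solution.

Suppose (i) holds. Since $\ba$ is partition regular it has at least two non-zero
entries, so we may put $\kappa:=|a_j|/\sum_{i \neq j}|a_i|>1$. Colour $u$ by
$\lfloor \log_\kappa\|u\|_\infty\rfloor$, using at most $1+\log_\kappa q$
colours. A solution of colour $m$ would give
\begin{equation*}
|a_j|\kappa^m \leq \|a_ju^{(j)}\|_\infty
\leq \sum_{i \neq j}|a_i|\|u^{(i)}\|_\infty
<\kappa^{m+1}\sum_{i \neq j}|a_i|=|a_j|\kappa^m,
\end{equation*}
which is impossible.

Suppose (ii) holds. Colour $u$ by $(v,c)$, where $p^v$ is the largest power of
$p$ dividing every coordinate of $u$, and $c$ is the residue modulo $p$ of the
first coordinate of $p^{-v}u$ that is not divisible by $p$. This uses at most
$(p-1)(1+\log_pq)$ colours. Given a solution of colour $(v,c)$, divide it by
$p^v$. The set $U:=\{i:p \nmid a_i\}$ is non-empty. Let $l$ be least such that
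$I:=\{i \in U: p \nmid u^{(i)}_l\}$ is non-empty. For each $i \in I$, coordinate
$l$ is the first coordinate of $u^{(i)}$ not divisible by $p$, so
$u^{(i)}_l \equiv c \pmod p$. The $l$th coordinate of the equation now reads
$c\sum_{i \in I}a_i \equiv 0 \pmod p$, contrary to (ii). This proves the claim.

For large $r$, apply Proposition \ref{prop.box} with $h:=\sum_i|a_i|$,
$n:=\lfloor r/2h^2\rfloor$ and $q:=\lfloor \exp(r/2K)\rfloor$. At most $r$
colours are used, so
\begin{equation*}
\log \RR_\ba(r) \geq n\log q-\log 2h=\Omega_\ba(r^2).
\end{equation*}
For the remaining $r$ it is enough that $\RR_\ba(r)\geq 2$. Finally
$C_\ba \leq 2$ by Theorem \ref{thm.upper}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.box}]
Fix a row $(a_1,\dots,a_d)$ of $M$ with sum $s \neq 0$. Write $\{y\}$ for the
fractional part of $y$ and $\|y\|$ for its distance to $\Z$. We colour the
integers $1 \leq x \leq q^n/2h$; note that these have $0<|sx| \leq q^n/2$.

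First suppose that $\|sx/q^i\| \geq 1/h$ for some $i \in [n]$. Take the least
such $i$ and give $x$ the colour $(i,\lfloor h^2\{x/q^i\}\rfloor)$. This uses at
most $h^2n$ colours. If $x_1,\dots,x_d$ is a solution in one of them then
\begin{equation*}
0=\sum_j a_j\frac{x_j}{q^i} \equiv \frac{sx_1}{q^i}
+\sum_ja_j\left(\left\{\frac{x_j}{q^i}\right\}-\left\{\frac{x_1}{q^i}\right\}\right)
\pmod 1.
\end{equation*}
The last sum has modulus less than $h\cdot h^{-2}$. Hence $\|sx_1/q^i\|<1/h$, a
contradiction.

For each remaining $x$ and each $i \in [n]$ there is a unique integer $\rho_i(x)$
with
\begin{equation*}
\rho_i(x) \equiv sx \pmod{q^i} \quad\text{and}\quad |\rho_i(x)|<q^i/h,
\end{equation*}
and in particular $\rho_n(x)=sx$. Put $\rho_0(x):=0$ and
\begin{equation*}
u_i(x):=\frac{\rho_i(x)-\rho_{i-1}(x)}{q^{i-1}} \text{ for }i \in [n].
\end{equation*}
These are integers of modulus at most $(q+1)/h \leq q$, and
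$\sum_iu_i(x)q^{i-1}=sx \neq 0$. Thus $u(x):=(u_i(x))_{i=1}^n$ lies in
$\{-q,\dots,q\}^n\setminus\{0\}$. Give $x$ the colour of $u(x)$, using $t$ new
colours.

Suppose that $x_1,\dots,x_d$ is a solution in one of the new colours. For any row
$(a_1',\dots,a_d')$ of $M$ and any $i\in[n]$, the integer $\sum_ja_j'\rho_i(x_j)$
is divisible by $q^i$ and has modulus less than $q^i$, so it is $0$. It follows
that $u(x_1),\dots,u(x_d)$ is a monochromatic solution in $\Z^n$, and we assumed
there were none.
\end{proof}

The same lower bound holds for the Brauer configuration $\{y,x,x+y,x+2y\}$
studied in \cite{CP20}. Colour $u$ by $\lfloor \log_2\|u\|_2^2\rfloor$. The
identity $\|x\|_2^2+\|x+2y\|_2^2-2\|x+y\|_2^2=2\|y\|_2^2$ shows that no
configuration is monochromatic. Proposition \ref{prop.box} with $h=3$,
$n=\lfloor r/18\rfloor$ and $q=\lfloor 2^{r/5}\rfloor$ then gives
$\exp(\Omega(r^2))$.

\section{Proof of Theorem \ref{thm.upper}}\label{sec.upper}

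As in \cite{San26}, it is enough to deal with three variables.

\begin{theorem}\label{thm.three}
Suppose that $a$ and $b$ are non-zero integers, and that $[N]$ has an
$r$-colouring with no monochromatic solution to $ax-ay=bz$. Then
$\log N=O(r^2(\log 2r)^5\log 2r|ab|)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm.upper} assuming Theorem \ref{thm.three}]
We may assume that $\ba$ is not invariant. Choose $I \subset [d]$ with
$\sum_{i \in I}a_i=0$ and $j \in I$ with $a_j \neq 0$. Put $a:=a_j$ and
$b:=-\sum_{i \notin I}a_i$, so that $1 \leq |ab| \leq h^2$. If $ax-ay=bz$ then we
solve $\sum_ia_ix_i=0$ by taking $x_j=x$, $x_i=y$ for $i \in I\setminus\{j\}$,
and $x_i=z$ for $i \notin I$.
\end{proof}

\subsection{Notation} From now on $G=\Z/P\Z$ for a prime $P$. Convolution and the
Fourier transform are taken with respect to counting measure, and we identify a
measure $\nu$ with its mass function, writing $\nu(f):=\sum_xf(x)\nu(x)$. For
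non-empty $X \subset G$ put
\begin{equation*}
\mu_X:=1_X/|X| \quad\text{and}\quad \nu_X:=\mu_X \ast \mu_{-X},
\quad\text{so that}\quad \wh{\nu_X}=|\wh{\mu_X}|^2.
\end{equation*}
When a non-empty set $A \subset B_0$ has density $\alpha:=|A|/|B_0|$ in $B_0$, we
write
\begin{equation*}
f_A(x):=\frac{|A \cap (A+x)|}{\alpha|A|}.
\end{equation*}
This function is supported on $A-A$, takes values in $[0,\alpha^{-1}]$, and has
$\wh{f_A}=|\wh{1_A}|^2/\alpha|A| \geq 0$.

For a non-empty set $\Gamma$ of characters and $\delta \in (0,2]$ let
$B(\Gamma,\delta)$ be the Bohr set of those $x \in G$ with
$|\gamma(x)-1| \leq \delta$ for all $\gamma \in \Gamma$. We call it regular if
\begin{equation}\label{eqn.reg}
|B(\Gamma,(1+\epsilon)\delta)| \leq (1+12|\Gamma|\epsilon)|B(\Gamma,\delta)|
\text{ whenever } 0 \leq \epsilon \leq 1/(12|\Gamma|).
\end{equation}
For an integer $u$ not divisible by $P$ write $u\cdot X:=\{ux:x \in X\}$ and
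$\Gamma^u:=\{x \mapsto \gamma(u^{-1}x):\gamma \in \Gamma\}$. Then
\begin{equation}\label{eqn.dilate}
B(\Gamma^u,\delta)=u\cdot B(\Gamma,\delta) \subset B(\Gamma,|u|\delta),
\end{equation}
and dilates of regular Bohr sets are regular. Both $C_1 \geq 1$ and
$c_1 \in (0,1]$ below are absolute constants.

\subsection{The main iteration lemma} The following is a form of the
Kelley--Meka density increment with the rank bound of Raghavan \cite{Rag26}. We
prove it because we need to combine many applications, and for this the
conclusion must keep the frequency set $\Gamma$ and apply to all measures.

\begin{lemma}\label{lem.it}
Suppose that $\theta \in (0,\frac12]$, $L:=\log 2\theta^{-1}$, and
$B_1=B(\Gamma,\delta)$ is regular with $|\Gamma| \leq D$ and $\delta \leq 1$.
Suppose that $A \subset B_0 \subset G$, that $A$ has density $\alpha \geq \theta$
in $B_0$, and that
\begin{equation*}
|B_0+B_1| \leq (1+\theta/100)|B_0| \quad\text{and}\quad \nu_{B_1}(A-A) \leq 1-\theta.
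\end{equation*}
Then there is a set $\Lambda$ of at most $C_1L^4$ characters such that
$\|1_A \ast \mu\|_\infty \geq \frac54\alpha$ for every probability measure $\mu$
supported on $B(\Gamma \cup \Lambda,c_1\delta/D^3L^4)$.
\end{lemma}

\begin{proof}
Write $f:=f_A$, and let $k$ be the least even integer with $k \geq 100L$. By
spectral positivity (Lemma \ref{lem.pos}) we have
$\|f\|_{L_k(\nu_{B_1})} \geq 1.9$. Sifting (Lemma \ref{lem.sift}) with
$K_0:=1.4$ then gives $X_0 \subset B_1$ with
\begin{equation*}
|X_0| \geq (\theta/2)^k|B_1| \quad\text{and}\quad \nu_{X_0}(\{f>K_0\}) \geq 0.99.
\end{equation*}
Suppose that $X_i$ and $K_i$ have been defined and $\nu_{X_i}(f)>3K_i$. Then
$\|f\|_{L_{20}(\nu_{X_i})} \geq \frac43\cdot 2K_i$, so we may sift again with
$K_{i+1}:=2K_i$. This gives $X_{i+1} \subset X_i$ with
$|X_{i+1}| \geq (\theta/2)^{20}|X_i|$ and
$\nu_{X_{i+1}}(\{f>K_{i+1}\}) \geq 0.99$. Since $f \leq \theta^{-1}$, the process
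stops after $O(L)$ steps. At that point we have $X \subset B_1$ and $K \geq 1.4$
with
\begin{equation}\label{eqn.X}
|X| \geq \exp(-O(L^2))|B_1|, \quad \nu_X(\{f>K\}) \geq 0.99,
\quad\text{and}\quad \nu_X(f) \leq 3K.
\end{equation}

By Lemma \ref{lem.bohr} there is a regular $B_2=B(\Gamma,\delta_2)$ with
$\delta/48D \leq \delta_2 \leq \delta/24D$. By \eqref{eqn.reg} we have
$|X+B_2+B_2| \leq 2|B_1| \leq \exp(O(L^2))|X|$. Almost-periodicity
(Lemma \ref{lem.cs}), applied with $S:=\{f>K\}$, gives $T \subset B_2$ with
$|T| \geq \exp(-O(L^4))|B_2|$ and $\nu_X \ast \nu_T(S) \geq 0.95$. Since
$f \geq K1_S$, Plancherel's theorem yields
\begin{equation*}
\frac{1}{|G|}\sum_\gamma \wh{f}(\gamma)|\wh{\mu_X}(\gamma)|^2|\wh{\mu_T}(\gamma)|^2
=\nu_X \ast \nu_T(f) \geq 0.95K.
\end{equation*}
Every summand is non-negative. Put
$\Delta:=\{\gamma:|\wh{\mu_T}(\gamma)| \geq 1/20\}$. The characters outside
$\Delta$ contribute at most $\nu_X(f)/400$, which is at most $0.01K$ by
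\eqref{eqn.X}. Hence
\begin{equation*}
\frac{1}{|G|}\sum_{\gamma \in \Delta}\wh{f}(\gamma) \geq 0.94K.
\end{equation*}

Apply Lemma \ref{lem.chang} to $T \subset B_2$. For suitable $C_1$ and $c_1$ it
gives a set $\Lambda$ of at most $C_1L^4$ characters such that
$|1-\gamma(x)| \leq 0.01$ for all $\gamma \in \Delta$ and all
$x \in B(\Gamma \cup \Lambda,c_1\delta/D^3L^4)$. A probability measure $\mu$ on
this Bohr set therefore has $|\wh{\mu}| \geq 0.99$ on $\Delta$. Since
$\sum_x1_A \ast \mu(x)=|A|$, we conclude that
\begin{equation*}
\frac{\|1_A \ast \mu\|_\infty}{\alpha}
\geq \frac{1}{\alpha|A|}\sum_x(1_A \ast \mu(x))^2
=\frac{1}{|G|}\sum_\gamma\wh{f}(\gamma)|\wh{\mu}(\gamma)|^2
\geq 0.98\cdot 0.94\cdot 1.4>\frac54.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.three}]
Put $H:=|ab|$ and $R:=2r$. By Bertrand's postulate we may choose the prime $P$
with $3HN<P \leq 6HN$. Let $A_1,\dots,A_R \subset G$ be the images of the colour
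classes and of their negatives. A solution to $ax-ay=bz$ in some $A_j$ would lift
to a solution in $\Z$, because $(2|a|+|b|)N<P$. Hence
\begin{equation}\label{eqn.free}
(A_j-A_j) \cap (ba^{-1}\cdot A_j)=\emptyset \text{ for all }j \in [R].
\end{equation}
Let $\Gamma_0:=\{x \mapsto \exp(2\pi ix/P)\}$ and $\delta_0:=1/2H$. Then
$B(\Gamma_0,\delta_0)$ lies in the image of $\{-N,\dots,N\}$, so its non-zero
elements are covered by the sets $A_j$. Fix the parameters
\begin{equation*}
\theta:=\frac{1}{8R},\quad L:=\log 2\theta^{-1},\quad
D:=1+\lceil 5C_1RL^5\rceil, \quad\text{and}\quad \epsilon:=\frac{\theta}{1200D}.
\end{equation*}

We shall construct Bohr sets
$B(\Gamma_0,\delta_0) \supset B(\Gamma_1,\delta_1) \supset \dots$ with
$|\Gamma_i| \leq D$. We track the hereditary densities
\begin{equation*}
S_{i,j}:=\inf\{\|1_{A_j} \ast \mu\|_\infty:
\mu \text{ is a probability measure on }B(\Gamma_i,\delta_i)\}.
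\end{equation*}
These lie in $[0,1]$, and they are non-decreasing in $i$ because the Bohr sets
are nested.

Suppose that we are at step $i$. Using Lemma \ref{lem.bohr}, choose regular Bohr
sets $B_0=B(\Gamma_i,\rho_0)$ and $B_1=B(\Gamma_i,\rho_1)$ with
\begin{equation*}
\delta_i/2 \leq \rho_0 \leq \delta_i \quad\text{and}\quad
\epsilon\rho_0/2H \leq \rho_1 \leq \epsilon\rho_0/H,
\end{equation*}
and put $B_2:=B(\Gamma_i,\epsilon\rho_1)$. By \eqref{eqn.reg} and
\eqref{eqn.dilate} we have $a\cdot B_1-a\cdot B_1 \subset B_0$, and
\begin{equation}\label{eqn.growth}
|B_0+b\cdot B_1| \leq (1+\theta/100)|B_0| \quad\text{and}\quad
|B_1+B_2| \leq (1+\theta/100)|B_1|.
\end{equation}

If $|B_1|=1$ then we stop. Otherwise $\nu_{a\cdot B_1}$ is supported in $B_0$ and
gives mass at most $\frac12$ to $0$, so the numbers
$\beta_j:=\nu_{a\cdot B_1}(A_j)$ sum to at least $\frac12$. Writing
$J:=\{j:\beta_j \geq 2\theta\}$, it follows that
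\begin{equation}\label{eqn.mass}
\sum_{j \in J}\beta_j \geq \frac14.
\end{equation}
Put $\delta':=c_1\rho_1/D^3L^4$. Each $j \in J$ falls into one of two cases.

\emph{Case 1: $S_{i,j}<\beta_j/2$.} The number $\beta_j$ is an average of
densities of $A_j$ on translates of $a\cdot B_1$, so
$\|1_{A_j} \ast \mu_{a\cdot B_1}\|_\infty \geq \beta_j$. If $\mu$ is a
probability measure on $a\cdot B_2$ then
$\|\mu_{a\cdot B_1} \ast \mu-\mu_{a\cdot B_1}\|_1 \leq \theta/50$ by
\eqref{eqn.growth}. Therefore
\begin{equation*}
\|1_{A_j} \ast \mu\|_\infty \geq \|1_{A_j} \ast \mu_{a\cdot B_1} \ast \mu\|_\infty
\geq \beta_j-\theta/50 \geq S_{i,j}+\beta_j/8.
\end{equation*}
In this case put $\Lambda_j:=\emptyset$.

\emph{Case 2: $S_{i,j} \geq \beta_j/2$}, so that $S_{i,j} \geq \theta$. Taking
$\mu=\mu_{B_0}$ in the definition of $S_{i,j}$, we find $x$ such that
$A:=(A_j-x) \cap B_0$ has density at least $S_{i,j}$ in $B_0$. By
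\eqref{eqn.free} the set $A-A$ misses $ba^{-1}\cdot A_j$, and
\begin{equation*}
\nu_{b\cdot B_1}(ba^{-1}\cdot A_j)=\nu_{a\cdot B_1}(A_j)=\beta_j \geq \theta.
\end{equation*}
In view of \eqref{eqn.growth} we may apply Lemma \ref{lem.it} with
$b\cdot B_1=B(\Gamma_i^b,\rho_1)$ in place of $B_1$. We get a set $\Lambda_j$ of
at most $C_1L^4$ characters such that
\begin{equation*}
\|1_{A_j} \ast \mu\|_\infty \geq \tfrac54S_{i,j} \geq S_{i,j}+\beta_j/8
\end{equation*}
for every probability measure $\mu$ on $B(\Gamma_i^b \cup \Lambda_j,\delta')$.

Now set
\begin{equation*}
\Gamma_{i+1}:=\Gamma_i^{ab} \cup \bigcup_{j \in J}\Lambda_j
\quad\text{and}\quad \delta_{i+1}:=\min\{\epsilon\rho_1,\delta'\}/H.
\end{equation*}
By \eqref{eqn.dilate}, the set
$B(\Gamma_i^{ab},\delta_{i+1})=ab\cdot B(\Gamma_i,\delta_{i+1})$ is contained in
both $a\cdot B_2$ and $B(\Gamma_i^b,\delta')$. Moreover
$a\cdot B_2 \subset B_0 \subset B(\Gamma_i,\delta_i)$. So the Bohr sets remain
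nested, and all the increments above hold on $B(\Gamma_{i+1},\delta_{i+1})$ at the
same time. By \eqref{eqn.mass},
\begin{equation}\label{eqn.potential}
\sum_{j=1}^RS_{i+1,j} \geq \sum_{j=1}^RS_{i,j}+\frac{1}{32}.
\end{equation}
Whenever $j$ is in Case 2, its hereditary density is at least $\theta$ and grows
by a factor of at least $\frac54$. This can happen at most $5L$ times for each
$j$. Hence $|\Gamma_{i+1}| \leq 1+5LR\cdot C_1L^4 \leq D$, and the step is
complete.

By \eqref{eqn.potential} we must stop at some step $i \leq 32R$. Since
$D=R^{O(1)}$, each step has $\delta_{i+1} \geq (RH)^{-O(1)}\delta_i$, so when we
stop $\rho_1 \geq (RH)^{-O(R)}$. Lemma \ref{lem.bohr} then gives
$1=|B_1| \geq (\rho_1/2\pi)^DP$, and so
\begin{equation*}
\log N \leq \log P=O(DR\log RH)=O(r^2(\log 2r)^5\log 2rH).\qedhere
\end{equation*}
\end{proof}

\appendix

\section{Bohr sets}

We quote two standard results. The first is recorded in \cite[\S4]{SS16}; the
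notion of regularity is Bourgain's \cite{Bou99}.

\begin{lemma}\label{lem.bohr}
Suppose that $\Gamma$ is a non-empty set of characters and $\delta \in (0,1]$.
Then $|B(\Gamma,\delta)| \geq (\delta/2\pi)^{|\Gamma|}|G|$, and
$B(\Gamma,\delta_*)$ is regular for some $\delta_* \in [\delta/2,\delta]$.
\end{lemma}

The second is Sanders's local version of Chang's theorem \cite{Cha02}.

\begin{lemma}\label{lem.chang}
Suppose that $B=B(\Gamma,\delta)$ is regular with $|\Gamma| \leq D$ and
$\delta \leq 1$, that $\ell \geq 1$, and that $T \subset B$ has
$|T| \geq e^{-\ell}|B|$. Then there is a set $\Lambda$ of $O(\ell)$ characters
and a width $\delta'=\Omega(\delta/D^2\ell)$ such that
\begin{equation*}
|1-\gamma(x)| \leq 0.01 \text{ whenever } |\wh{\mu_T}(\gamma)| \geq 1/20
\text{ and } x \in B(\Gamma \cup \Lambda,\delta').
\end{equation*}
\end{lemma}

This is \cite[Lemma D.1]{San26} with $\epsilon=1/20$, $k=O(\ell)$ and $B_0=B$.
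For the sets $B_1$ and $B_2$ of that lemma take regular Bohr sets on $\Gamma$
whose widths are small constant multiples of $\delta/Dk$ and $\delta/D^2k$
respectively. For the width of its output take a small constant multiple of
$1/k$.

\section{Spectral positivity}

The argument here is that of Kelley and Meka \cite{KM23}, in the local form of
\cite[Appendix B]{San26}.

\begin{lemma}\label{lem.pos}
Suppose that $\theta \in (0,\frac12]$, that $A \subset B_0$ has density
$\alpha \geq \theta$ in $B_0$, and that $B_1$ is non-empty with
$|B_0+B_1| \leq (1+\theta/100)|B_0|$ and $\nu_{B_1}(A-A) \leq 1-\theta$. Then
$\|f_A\|_{L_k(\nu_{B_1})} \geq 1.9$ for every even $k \geq 100\log 2\theta^{-1}$.
\end{lemma}

\begin{proof}
Write $\nu:=\nu_{B_1}$ and
$g:=(1_A-\alpha1_{B_0}) \ast (1_{-A}-\alpha1_{-B_0})/\alpha|A|$. Expanding,
\begin{equation*}
g(x)=f_A(x)-\frac{|A \cap (B_0+x)|}{|A|}-\frac{|A \cap (B_0-x)|}{|A|}
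+\frac{|B_0 \cap (B_0+x)|}{|B_0|}.
\end{equation*}
For $x \in B_1-B_1$ we have
$|B_0 \setminus (B_0\pm x)| \leq |B_0+B_1|-|B_0| \leq |A|/100$, so all three
fractions lie in $[0.99,1]$. Hence $|1+g-f_A| \leq 0.02$ on the support of $\nu$.
In particular $|g| \geq 0.98$ on a set of $\nu$-measure at least $\theta$.

Since $\wh{g} \geq 0$ and $\wh{\nu} \geq 0$ we have $\nu(g^m) \geq 0$ for every
integer $m \geq 0$. Discarding the odd terms in the binomial expansion gives
\begin{equation*}
\nu((1+g)^k) \geq \sum_{m \text{ even}}\binom{k}{m}\nu(g^m)
\geq \theta\sum_{m \text{ even}}\binom{k}{m}0.98^m \geq \frac{\theta}{2}\cdot 1.98^k.
\end{equation*}
It follows that $\|f_A\|_{L_k(\nu)} \geq 1.98e^{-1/100}-0.02 \geq 1.9$.
\end{proof}

\section{Sifting}

This too comes from \cite{KM23}. We arrange for it to produce a single set, which
makes it easy to iterate.

\begin{lemma}\label{lem.sift}
Suppose that $A \subset B_0$ has density $\alpha>0$ in $B_0$, that $B_1=-B_1$ has
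$|B_0+B_1| \leq 2|B_0|$, and that $X \subset B_1$ is non-empty. Suppose also that
$k \geq 20$ is an integer, $K \geq 1$, and
$\|f_A\|_{L_k(\nu_X)} \geq \frac43K$. Then there is $X' \subset X$ with
\begin{equation*}
|X'| \geq (\alpha/2)^k|X| \quad\text{and}\quad \nu_{X'}(\{f_A>K\}) \geq 0.99.
\end{equation*}
\end{lemma}

\begin{proof}
Choose $s_1,\dots,s_k$ independently and uniformly from $Y:=B_0+B_1$, and let
$X':=\{x \in X: x+s_i \in A \text{ for all }i\}$. We have $A-x \subset Y$ for all
$x \in X$. So for $x,x' \in X$ the probability that $x+s_i$ and $x'+s_i$ both lie
in $A$ is exactly $\beta f_A(x-x')$, where
$\beta:=\alpha|A|/|Y| \geq \alpha^2/2$. Put
$\phi:=1-100\cdot 1_{\{f_A \leq K\}}$. Then
\begin{equation*}
\E\sum_{x,x' \in X'}\phi(x-x')=\beta^k|X|^2\nu_X(\phi f_A^k)
\geq \beta^k|X|^2K^k((4/3)^k-100) \geq \beta^k|X|^2,
\end{equation*}
since $(4/3)^{20}>101$. For some outcome, then, $X'$ is non-empty and
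\begin{equation*}
|X'|^2(1-100\nu_{X'}(\{f_A \leq K\})) \geq \beta^k|X|^2.
\end{equation*}
Both conclusions follow.
\end{proof}

\section{Almost-periodicity}

Finally we need the sampling argument of Croot and Sisask \cite{CS10}.

\begin{lemma}\label{lem.cs}
Suppose that $X,B,S \subset G$ with $X$ non-empty and $0 \in B=-B$, and that
$|X+B+B| \leq e^\ell|X|$ for some $\ell \geq 1$. Then there is $T \subset B$ with
\begin{equation*}
|T| \geq \exp(-O(\ell^2))|B| \quad\text{and}\quad
\nu_X \ast \nu_T(S) \geq \nu_X(S)-0.04.
\end{equation*}
\end{lemma}

\begin{proof}
Write $Z:=X+B+B$ and $F:=1_S \ast \mu_X$, so that $\nu_X(S)$ is the mean of $F$
over $X$. Choose $n=O(\ell)$ with $2e^{-n/5000}e^\ell \leq 1/200$. For
$\mathbf{x} \in X^n$ put
\begin{equation*}
F_{\mathbf{x}}(y):=\frac1n\sum_{i=1}^n1_S(y-x_i).
\end{equation*}
Call $\mathbf{x}$ good if $|F_{\mathbf{x}}(y)-F(y)|>0.01$ for at most $|X|/100$
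elements $y \in Z$. For fixed $y$ and uniformly random $\mathbf{x}$, Hoeffding's
inequality shows that such a deviation has probability at most $2e^{-n/5000}$. By
Markov's inequality at least half of the elements of $X^n$ are good.

Write $\mathbf{1}:=(1,\dots,1)$. If $\mathbf{x}$ is good and $t \in B$ then
$\mathbf{x}+t\mathbf{1} \in Z^n$. By the pigeonhole principle there is
$\mathbf{w} \in Z^n$ such that
\begin{equation*}
T:=\{t \in B:\mathbf{w}-t\mathbf{1} \text{ is a good element of }X^n\}
\end{equation*}
has size at least $\frac12(|X|/|Z|)^n|B| \geq \exp(-O(\ell^2))|B|$.

Suppose that $t,t' \in T$. For every $y \in X$, both $y$ and $y+t-t'$ lie in $Z$,
and
\begin{equation*}
F_{\mathbf{w}-t\mathbf{1}}(y)=F_{\mathbf{w}-t'\mathbf{1}}(y+t-t').
\end{equation*}
Hence $|F(y+t-t')-F(y)| \leq 0.02$ for all but at most $0.02|X|$ elements
$y \in X$. Since $0 \leq F \leq 1$, the mean of $F(y+t-t')$ over $y \in X$ is at
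least $\nu_X(S)-0.04$. Averaging over $t,t' \in T$ gives the result.
\end{proof}

\begin{thebibliography}{MMPZ26}

\bibitem[AH72]{AH72}
H.~Abbott and D.~Hanson. A problem of Schur and its generalizations.
\emph{Acta Arith.}, 20(2):175--187, 1972.

\bibitem[Beh46]{Beh46}
F.~A. Behrend. On sets of integers which contain no three terms in arithmetical
progression. \emph{Proc. Nat. Acad. Sci. U.S.A.}, 32:331--332, 1946.

\bibitem[Bou99]{Bou99}
J.~Bourgain. On triples in arithmetic progression.
\emph{Geom. Funct. Anal.}, 9(5):968--984, 1999.

\bibitem[BS23]{BS23}
T.~F. Bloom and O.~Sisask. The Kelley--Meka bounds for sets free of three-term
arithmetic progressions. \emph{Essential Number Theory}, 2(1):15--44, 2023.

\bibitem[CDW22]{CDW22}
Y.~Chang, J.~A. De~Loera, and W.~J. Wesley. Rado numbers and SAT computations,
2022, arXiv:2210.03262.

\bibitem[Cha02]{Cha02}
M.-C. Chang. A polynomial bound in Freiman's theorem.
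\emph{Duke Math. J.}, 113(3):399--419, 2002.

\bibitem[CP20]{CP20}
J.~Chapman and S.~Prendiville. On the Ramsey number of the Brauer configuration.
\emph{Bull. Lond. Math. Soc.}, 52(2):316--334, 2020.

\bibitem[CS10]{CS10}
E.~S. Croot and O.~Sisask. A probabilistic technique for finding almost-periods
of convolutions. \emph{Geom. Funct. Anal.}, 20(6):1367--1396, 2010.

\bibitem[CS17]{CS17}
K.~Cwalina and T.~Schoen. Tight bounds on additive Ramsey-type numbers.
\emph{J. Lond. Math. Soc.}, 96(3):601--620, 2017.

\bibitem[Fei26]{Fei26}
Y.~Fei. Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma,
2026, arXiv:2611.38354.

\bibitem[FK06]{FK06}
J.~Fox and D.~J. Kleitman. On Rado's boundedness conjecture.
\emph{J. Combin. Theory Ser. A}, 113(1):84--100, 2006.

\bibitem[HKL26]{HKL26}
K.~Hosseini, Z.~Kelley, and S.~Lovett. Improvements and barriers on the
Bogolyubov--Ruzsa theorem, 2026, arXiv:2612.03344.

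\bibitem[HLPP26]{HLPP26}
S.~Hegde, A.~Lott, G.~Petridis, and N.~R. Ponagandla. Refined upper bounds on
Schur-like numbers, 2026, arXiv:2608.03661.

\bibitem[KM23]{KM23}
Z.~Kelley and R.~Meka. Strong bounds for $3$-progressions, 2023,
arXiv:2302.05537.

\bibitem[Ko\'s25]{Kos25}
T.~Ko\'sciuszko. Schur-like numbers and a lemma of Shearer, 2025,
arXiv:2507.21656.

\bibitem[MMPZ26]{MMPZ26}
R.~Miyazaki, E.~Mulrenin, C.~Pohoata, and M.~Zheng. Improved Ramsey bounds for
generalized Schur equations, 2026, arXiv:2605.15147.

\bibitem[Rad33]{Rad33}
R.~Rado. Studien zur Kombinatorik. \emph{Math. Z.}, 36:424--480, 1933.

\bibitem[Rag26]{Rag26}
R.~Raghavan. Improved bounds for $3$-progressions, 2026, arXiv:2603.27045.

\bibitem[San26]{San26}
T.~Sanders. On Rado's single equation theorem, 2026, arXiv:2603.18179.

\bibitem[Sch16]{Sch16}
I.~Schur. \"Uber die Kongruenz $x^m+y^m\equiv z^m \pmod p$.
\emph{Jahresber. Dtsch. Math.-Ver.}, 25:114--117, 1916.

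\bibitem[SS16]{SS16}
T.~Schoen and O.~Sisask. Roth's theorem for four variables and additive
structures in sums of sparse sets. \emph{Forum Math. Sigma}, 4:e5, 2016,
arXiv:1408.2568.

\end{thebibliography}

\end{document}
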